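# Undecidability of the Behaviors of Passive Linear Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** The black box functor of Baez and Fong sends an open circuit to the Lagrangian relation between the potentials and currents at its terminals. We study its image on circuits of resistors, inductors and capacitors. For two terminals this image is described by the Bott–Duffin theorem. Describing it in general is the classical problem of transformerless synthesis. We prove that this problem is undecidable, already for 49 terminals and rational functions of degree at most 18. Membership in the closure of the image is undecidable for 61 terminals. Both results persist when only two of the three kinds of component are allowed. Neither the image nor its closure is semialgebraic in bounded degree, and the size of the smallest circuit with a given behavior has no computable bound.

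## 1. Introduction

In 1931 Brune [Br] identified the impedances of passive two-terminal circuits with the positive-real rational functions. His circuits used transformers. In 1949 Bott and Duffin [BD] showed that resistors, inductors and capacitors suffice. Brune's theorem extends to any number of terminals [AV], but the search for a corresponding extension of the Bott–Duffin theorem has remained unfinished.

Baez and Fong [BF] gave a natural setting for this question. Their main theorem constructs a hypergraph functor
$$\blacksquare\colon \mathrm{Circ}\to\mathrm{LagRel}$$
from open circuits to Lagrangian relations; see also [BCR]. Over the field $\mathbb R(s)$, the category $\mathrm{Circ}$ has a hypergraph subcategory $\mathrm{RLCCirc}$, in which every edge is a resistor, an inductor or a capacitor. Their theorem says which relation a given circuit has. To complete it, one would like to say which relations occur.

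Several neighboring questions have good answers. When all the impedances allowed in [BF] are available, the power functionals that occur are exactly the Dirichlet forms. Cockett, Kalra and Srinivasan [CKS] give normal forms for resistor networks. Milton and Seppecher [MS] characterize the responses of RLC circuits at a single frequency, and Fialkow and Gerst [FG] characterize single transfer functions. Guevara Vasquez, Milton and Onofrei [GMO] characterize the full frequency response of networks of springs and masses. We show that the full frequency response of RLC circuits admits no effective characterization.

Call a matrix $Y$ over $\mathbb R(s)$, indexed by a finite set $T$, **realizable** if its graph $\{(\psi,Y\psi)\}$ equals $\blacksquare(\Gamma)$ for some $\Gamma\colon\varnothing\to T$ in $\mathrm{RLCCirc}$. Call it **approximable** if some sequence of realizable matrices converges to it at every real $s>0$.

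**Theorem 1.1.** *Consider symmetric $n\times n$ matrices over $\mathbb Q(s)$ whose entries have numerators and denominators of degree at most $18$.*

1. *For each $n\ge 49$, it is undecidable whether such a matrix is realizable.*
2. *For each $n\ge 61$, it is undecidable whether such a matrix is approximable.*

*The same holds with LC, RC or RL circuits in place of RLC circuits.*

The proof is a reduction from Post's correspondence problem. An **instance** is a list of $m$ pairs $(u_j,v_j)$ of binary words, with no pair consisting of two empty words. A **finite solution** is a nonempty sequence $j_1,\dots,j_r$ with $u_{j_1}\cdots u_{j_r}=v_{j_1}\cdots v_{j_r}$. An **infinite solution** is an infinite sequence such that for every $r$ these two words are **comparable**, meaning that one is a prefix of the other.

**Theorem 1.2.** *From an instance with $m$ pairs one can compute a symmetric matrix $\widetilde Y$ over $\mathbb Q(s)$, of size $4m+29$ and with entries of degree at most $18$, such that:*

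1. *$\widetilde Y$ is realizable if and only if the instance has a finite solution;*
2. *$\widetilde Y$ is approximable if and only if the instance has an infinite solution.*

*In both cases LC circuits suffice. If a circuit with $\nu$ nodes realizes $\widetilde Y$, there is a finite solution of length at most $\nu$.*

At low frequency, the potential at a node is a weighted average of the terminal potentials. We treat the weights as barycentric coordinates, so that each node stores a point of $\mathbb R^3$. Our matrix attains equality in an inequality which forces capacitors, in any realization, to join nodes storing consecutive states of a computation. Kirchhoff's current law forces the computation to continue until it accepts.

The converse needs a circuit whose behavior is fixed before the computation, or even its length, is known. We obtain one by adding components that hide everything but the second moments of the stored points, and then correcting these moments by interpolation.

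We do not know the least number of terminals for which realizability is undecidable. In particular, we leave the case of three terminals open.

### 1.1 Plan of the paper

The three parts answer three questions.

I. What does a behavior reveal about the inside of a circuit?

II. How can a circuit hide a computation?

III. Why must every circuit with the same behavior contain one?

In Part I we recall response matrices (Section 2) and extract from an approximable matrix a measure called a skeleton (Section 3). In Part II we encode solutions as flows (Section 4) and turn flows into circuits (Section 5). In Part III we read a solution from a skeleton (Section 6) and prove the main theorem and its corollaries (Section 7).

# Part I. Responses of Circuits

This part applies to arbitrary RLC circuits. Its goal is Theorem 3.2.

## 2. Response matrices

An RLC circuit is a finite graph whose edges have admittances $g$, $g/s$ or $gs$, with $g>0$. These are its resistors, inductors and capacitors. The **power** of a potential $\phi$ is
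$$\sum_{\text{edges}}(\text{admittance})\,(\nabla\phi)^2,$$
where $\nabla\phi$ is the difference of $\phi$ across the edge. This is twice the extended power functional of [BF].

Let $T$ be a set of nodes, the terminals. We may discard connected components that miss $T$. For $s>0$, each $\psi\in\mathbb R^T$ then has a unique extension obeying Kirchhoff's current law off $T$. This extension minimizes the power, and the minimum is $\psi^\top Y(s)\psi$. The symmetric rational matrix $Y$, a Schur complement of the Laplacian, is the **response** of the circuit. By the maximum principle, the extension has value $t(k)\cdot\psi$ at a node $k$, where $t(k)\in\mathbb R^T$ is a probability vector depending on $s$.

By [BF, Thm. 1.1], the black box of this circuit, viewed as a morphism $\varnothing\to T$, is the graph of $Y$. If the output map of an open circuit is not injective, its black box constrains the potentials and so is not a graph. Thus the realizable matrices are exactly the responses.

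We use three standard facts.

**Elimination.** A real Dirichlet form is a form $\sum\kappa_{kl}(\phi_k-\phi_l)^2$, summed over unordered pairs, with $\kappa_{kl}\ge0$. Minimizing it over some of its variables gives a Dirichlet form in the others [BF, Thm. 3.3].

**Convergence.** For $\operatorname{Re}s>0$, all admittances have positive real part. Hence, for real $\psi$, the function $\psi^\top Y(s)\psi=\sum(\text{admittance})|\nabla\phi|^2$ is holomorphic there with nonnegative real part. By Vitali's theorem, applied after a Cayley transform, pointwise convergence of responses on $(0,\infty)$ implies convergence of their derivatives there.

**Change of variable.** Write
$$\widetilde Y(s)=Y(s^2)/s .$$
This operation turns the admittances $g$ and $gs$ into $g/s$ and $gs$. So $Y$ is the response of an RC circuit if and only if $\widetilde Y$ is the response of an LC circuit. Likewise, this holds if and only if $Y(1/s)$ is the response of an RL circuit. The same equivalences hold for pointwise limits.

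## 3. Skeletons

Fix a partition of $T$ into **blocks**. For a block $e$, let $\Sigma_e\subset\mathbb R^T$ be the simplex of probability vectors supported in $e$. Let
$$Y(s)=Y_0+sY_1+O(s^2)$$
be a symmetric rational matrix, regular at $0$, such that $Y_0$ is block diagonal with zero row sums.

**Definition 3.1.** A **skeleton** of $Y$ is a finite positive measure $c$ on $\bigcup_{e\ne e'}\Sigma_e\times\Sigma_{e'}$, invariant under $(t,t')\mapsto(t',t)$, with the following properties.

- **(S1)** If $\alpha,\beta\in T$ lie in different blocks, then $\int t_\alpha t'_\beta\,dc=-(Y_1)_{\alpha\beta}$.
- **(S2)** The matrix $Y_1-\frac12\int(t-t')(t-t')^\top dc$ is positive semidefinite.
- **(S3)** Suppose $\psi$ is constant on each block and $Y(s)\psi=s\eta$, where $\eta$ is a constant vector vanishing on a block $e$. Then for every Lipschitz function $f$,
$$\int_{t\in\Sigma_e}f(t)\;\psi\cdot(t-t')\,dc=0 .$$

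One should think of $c$ as recording the capacitance between nodes at positions $t$ and $t'$.

**Theorem 3.2.** *If $\widetilde Y$ is approximable, then $Y$ has a skeleton. If $\widetilde Y$ is realized by an RLC circuit with $\nu$ nodes, then $Y$ has a skeleton whose marginal is supported on at most $\nu$ points.*

*Proof.* Write $\partial=s\,d/ds$. For each small $\varepsilon>0$, put $s=\sqrt\varepsilon$. Choose an RLC circuit with response $R$ such that, at this value of $s$, the matrices $sR$, $s\partial R$ and $s\partial^2R$ are within $\varepsilon^3$ of the corresponding matrices for $\widetilde Y$. If $\widetilde Y$ is realizable, use the same circuit for every $\varepsilon$. Implied constants below do not depend on the circuit or on $\varepsilon$. They depend on the parameter $\delta$ introduced in Step 2 only where we write $O_\delta$.

*Step 1: energy estimates.* Let $L$ be the bilinear form of the power, and put $E=sL$. Split $E=G+C$ by assigning the inductors to $G$, the capacitors to $C$, and half of each resistor to each. Write $t_\alpha$ for the function $k\mapsto t(k)_\alpha$. For a bilinear form $B$, write $B(f)=B(f,f)$ and let $B[t]$ be the matrix with entries $B(t_\alpha,t_\beta)$.

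We have $s\partial L=C-G$ and $\partial^2L\le L$. If $f$ vanishes on $T$, then $L(t_\alpha,f)=0$. Differentiating this identity gives
$$E(\partial t_\alpha,f)=(G-C)(t_\alpha,f)=2G(t_\alpha,f).$$
Since $\partial t_\alpha$ vanishes on $T$, differentiating $R=L[t]$ gives
$$sR=(G+C)[t],\qquad s\partial R=(C-G)[t],\qquad 2E(\partial t_\alpha)\le s(R-\partial^2R)_{\alpha\alpha}.$$
Now $\widetilde Y=Y_0/s+sY_1+O(s^3)$, and $1-\partial^2$ kills the first two terms. Therefore
$$G[t]=Y_0+O(\varepsilon^2),\qquad C[t]=\varepsilon Y_1+O(\varepsilon^2),\tag{1}$$
and $E(\partial t_\alpha)=O(\varepsilon^2)$. By Cauchy–Schwarz,
$$|G(t_\alpha,f)|\le O(\varepsilon)\,E(f)^{1/2}\quad\text{whenever } f|_T=0.\tag{2}$$

*Step 2: mixed nodes.* Put $\zeta_e=\sum_{\alpha\in e}t_\alpha$. By (1), $G(\zeta_e)=O(\varepsilon^2)$. Fix $0<\delta\le\frac14$ and define the disjoint sets
$$N_e=\{k:\zeta_e(k)\ge1-\delta\}.$$
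Call a node **mixed** if it lies in none of them. Call an edge **local** if both its ends lie in the same $N_e$. We claim that the nonlocal edges contribute $O_\delta(\varepsilon^{3/2})$ to $G(t_\alpha)$.

We use the cutoff argument familiar from Caccioppoli's inequality. Let
$$\chi=\min\{1,(1-\max_e\zeta_e)/\delta\}.$$
Then $\chi=0$ on $T$, $\chi=1$ on mixed nodes, and $G(\chi)=O_\delta(\varepsilon^2)$. On an edge $kl$ we have the identity
$$(\nabla(\chi t_\alpha))^2=\nabla t_\alpha\,\nabla(\chi^2t_\alpha)+t_\alpha(k)t_\alpha(l)(\nabla\chi)^2.$$
So $X=G(\chi t_\alpha)$ satisfies $X\le G(t_\alpha,\chi^2t_\alpha)+G(\chi)$.

Next, $G(\chi^2t_\alpha)\le2X+2G(\chi)$. Also $C(\chi^2t_\alpha)=O_\delta(\varepsilon)$, because $\chi^2t_\alpha$ is a Lipschitz function of $t$. Thus (2) gives $X\le O_\delta(\varepsilon)(X+\varepsilon)^{1/2}$, and hence $X=O_\delta(\varepsilon^{3/2})$.

On an edge with a mixed end, $|\nabla t_\alpha|\le|\nabla(\chi t_\alpha)|+|\nabla\chi|$. On an edge from $N_e$ to a different $N_{e'}$, $|\nabla t_\alpha|\le1\le2|\nabla\zeta_e|$. The claim follows.

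*Step 3: the measure.* Write $E=G^{\rm loc}+E'$, where $G^{\rm loc}$ is the part of $G$ on local edges. Eliminate the mixed nodes from $E'$. This gives a Dirichlet form $K$ on $\bigcup_e N_e$, with coefficients $\kappa_{kl}$. No local edge meets a mixed node, so $t_\alpha$ already minimizes $E'$ in the eliminated variables. Consequently
$$K[t]=E'[t]=\varepsilon Y_1+O_\delta(\varepsilon^{3/2}).\tag{3}$$
For the same reason, $E^*=G^{\rm loc}+K$ satisfies
$$E^*(t_\alpha,f)=\sum_{\beta\in T}sR_{\alpha\beta}\,f(\beta)\tag{4}$$
for every function $f$ on $\bigcup_eN_e$.

Let $\delta\to0$ along a sequence, and let $\varepsilon\to0$ so quickly that the error in (3) is $o(\varepsilon)$. Call a pair $(k,l)$ **crossing** if its nodes lie in different sets $N_e$. Some $\zeta_e$ changes by at least $\frac12$ across each crossing pair, so the sum of $\kappa_{kl}$ over these pairs is $O(\varepsilon)$.

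Place mass $\kappa_{kl}/\varepsilon$ at $(t(k),t(l))$ for each ordered crossing pair. Let $c$ be a weak limit of these measures along a subsequence. It is symmetric and is supported on $\bigcup_{e\neq e'}\Sigma_e\times\Sigma_{e'}$. If every circuit used has $\nu$ nodes, its marginal is supported on at most $\nu$ points. Dropping the noncrossing pairs from (3) proves (S2).

*Step 4: property (S1).* Let $\alpha\in e$ and $\beta\notin e$, and let $\iota$ be the indicator function of $N_e$. By (4),
$$sR_{\alpha\beta}=E^*(t_\beta,\iota t_\alpha)-E^*(t_\alpha,\iota t_\beta)=\sum_{k\in N_e,\ l\notin N_e}\kappa_{kl}\big(t_\beta(k)t_\alpha(l)-t_\alpha(k)t_\beta(l)\big).$$
Divide by $\varepsilon$ and pass to the limit. The left side tends to $(Y_1)_{\alpha\beta}$, and $t_\beta$ vanishes on $\Sigma_e$. This gives (S1).

*Step 5: property (S3).* Put $\phi=\psi\cdot t$. Since $\widetilde Y\psi=s\eta$, Step 1 gives
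$$sR\psi=\varepsilon\eta+O(\varepsilon^3),\qquad G(\phi)=O(\varepsilon^3).$$
Let $\bar\phi$ take on each $N_{e'}$ the value that $\psi$ takes on $e'$. Then $\phi-\bar\phi$ is $O(\delta)$ and vanishes on $T$, so $E^*(\phi,\phi-\bar\phi)=0$. The crossing pairs contribute $O(\delta\varepsilon)$ to this expression. The other pairs contribute their share of $E^*(\phi)$. Hence the noncrossing part of $K(\phi)$ is $O(\delta\varepsilon)$.

Let $F=f(t)$ on $N_e$ and $F=0$ elsewhere. As $\eta$ vanishes on $e$, (4) gives $E^*(\phi,F)=O(\varepsilon^3)$. On noncrossing pairs, $|\nabla F|=O(|\nabla t|)$. By Cauchy–Schwarz, $G^{\rm loc}(\phi,F)=O(\varepsilon^{3/2})$, and the noncrossing part of $K(\phi,F)$ is $O(\sqrt\delta\,\varepsilon)$. What remains is
$$\sum_{k\in N_e,\ l\notin N_e}\kappa_{kl}\,f(t(k))\,\big(\phi(k)-\phi(l)\big)=o(\varepsilon).$$
Dividing by $\varepsilon$ and passing to the limit proves (S3). ∎

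# Part II. Circuits from Words

Fix an instance with $m$ pairs. In this part we construct the matrix $\widetilde Y$ and prove the "if" directions of Theorem 1.2.

## 4. Flows

### 4.1 Words as points

We encode pairs of words by $3\times3$ matrices, an idea due to Paterson [Pa]. Take the alphabet to be the digits $\{1,4\}$, and let $[u]$ be the decimal fraction $0.u$. Define
$$M_j(x,y,z)=\big(x+[u_j]y-[v_j]z,\ 10^{-|u_j|}y,\ 10^{-|v_j|}z\big),\qquad p_0=(0,1,1).$$
Given indices $j_1,j_2,\dots$, put $p_r=M_{j_r}p_{r-1}$. If $u=u_{j_1}\cdots u_{j_r}$ and $v=v_{j_1}\cdots v_{j_r}$, then
$$p_r=\big([u]-[v],\ 10^{-|u|},\ 10^{-|v|}\big).$$
These points lie in the box $\Omega=[-5,5]^3$ and have $z>0$. They are distinct, because $y+z$ strictly decreases with $r$.

Define a tetrahedron and a triangle by
$$P=\{|x|\le y+z,\ y\le5,\ z\le5\},\qquad A=\{x=0,\ y\ge0,\ z\ge0,\ y+z\le\tfrac32\}.$$

**Lemma 4.1.** *We have $p_r\in P$ if and only if $u$ and $v$ are comparable. We have $p_r\in A$ if and only if $j_1,\dots,j_r$ is a finite solution.*

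*Proof.* If the words are comparable, then $|x|\le\frac49\max(y,z)$. Otherwise they first differ at a position $i\le\min(|u|,|v|)$, and
$$|x|\ge(3-\tfrac49)10^{-i}>2\cdot10^{-i}\ge y+z.$$
For the second claim, $x=0$ exactly when $u=v$, and $y+z\le\frac32$ exactly when $r\ge1$. ∎

### 4.2 The terminals

Fix a tetrahedron $\Delta$ containing $\Omega$ in its interior. Fix another tetrahedron $\Delta_-\subset\{z\le0\}$ containing $\Omega\cap\{z\le0\}$. Both are to have rational vertices.

There are $m+4$ **instruction types** $e$. Each has a simplex $P_e$, an input rate $a_e$, an output rate $b_e$ and a linear map $M_e$.

| type $e$ | $P_e$ | $a_e$ | $b_e$ | $M_e$ |
|---|---|---|---|---|
| $\mathsf{start}$ | $\{p_0\}$ | 0 | 1 | identity |
| $\mathsf{source}$ | $\Delta$ | 0 | 1 | identity |
| $\mathsf{step}_j$, $1\le j\le m$ | $P$ | 2 | 1 | $M_j$ |
| $\mathsf{accept}$ | $A$ | 1 | 0 | identity |
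| $\mathsf{dump}$ | $\Delta_-$ | 1 | 0 | identity |

There are also four **relay types**: $\mathsf{link}^+$ and $\mathsf{link}^-$ with $P_e=\Delta$, and $\mathsf{pad}^+$ and $\mathsf{pad}^-$ with $P_e=\{0\}$.

For each type $e$ we take a block of terminals, also called $e$, with one terminal for each vertex of $P_e$. We add seven **anchors**, each forming a block by itself. There is one anchor for each relay type, and one for each of the three values of $(a_e,b_e)$. Write $e^*$ for the anchor of the type $e$. Altogether
$$|T|=(4m+12)+10+7=4m+29.$$

For $p$ in the affine hull of $P_e$, let $t_e(p)\in\mathbb R^T$ be its vector of barycentric coordinates, supported in the block $e$. Let $\pi\colon\mathbb R^T\to\mathbb R^3$ be the linear map sending each terminal to its vertex and each anchor to $0$. Then $\pi\colon\Sigma_e\to P_e$ is a bijection with inverse $t_e$.

### 4.3 Flows and their moments

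**Definition 4.2.** A **flow** is a set of **items** together with a real matrix $w$ indexed by them. Each item $i$ has an instruction type $e(i)$, a point $p(i)\in P_{e(i)}\cap\Omega$ and a real weight $d_i\ne0$. We require
$$\sum_kw_{ik}=b_{e(i)}d_i,\qquad\sum_iw_{ik}=a_{e(k)}d_k,\qquad w_{ik}\ne0\ \Rightarrow\ M_{e(i)}p(i)=p(k).$$
A flow is **positive** if all $d_i>0$ and all $w_{ik}\ge0$. We allow finite flows, and countable positive flows with $\sum d_i<\infty$. Writing $t_i=t_{e(i)}(p(i))$, the **moment** of the flow is
$$\sum_id_i\,t_it_i^\top,$$
regarded as a matrix indexed by the terminals of the instruction blocks.

Flows can be rescaled, and added by disjoint union. The moment respects both operations.

Write $\langle e,p\rangle=t_e(p)t_e(p)^\top$, a polynomial of degree at most two in $p$. For the types with $a_e>0$, define
$$U_e(p)=\begin{cases}2\langle\mathsf{source},p\rangle+\langle e,p\rangle+\langle\mathsf{dump},M_jp\rangle&\text{if } e=\mathsf{step}_j,\\ \langle\mathsf{source},p\rangle+\langle e,p\rangle&\text{if } e=\mathsf{accept}\text{ or }\mathsf{dump}.\end{cases}$$
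Let $F_{\mathsf{accept}}=\{0\}\times\{0,\frac14,\frac12\}^2$. For the steps and the dump let
$$F_e=F=\{-1,0,1\}\times\{3,4,5\}\times\{-2,-1,0\}.$$
Then $F_e\subset P_e\cap\Omega$ and $M_jF\subset\Omega\cap\{z\le0\}$. Hence, for $q\in F_e$, the matrix $U_e(q)$ is the moment of a positive flow. In this flow a source feeds an item of type $e$, which in the case of a step feeds a dump.

By Lagrange interpolation in each coordinate, every polynomial $f$ of degree at most two on the affine hull of $P_e$ satisfies
$$f(p)=\sum_{q\in F_e}\ell_{e,q}(p)f(q).$$
Fix an integer $K_0$ bounding all the $|\ell_{e,q}|$ on the points of $\Omega$ where they are defined. It does not depend on the instance. Put
$$W=\langle\mathsf{start},p_0\rangle-\langle\mathsf{source},p_0\rangle+3K_0\sum_{e:\,a_e>0}\ \sum_{q\in F_e}U_e(q).\tag{5}$$

**Proposition 4.3.**

1. *$W$ is rational and positive definite, and is the moment of a finite flow $\mathcal F^\circ$.*
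2. *If the instance has a finite solution, $W$ is the moment of a finite positive flow.*
3. *If it has an infinite solution, $W$ is the moment of a countable positive flow.*

*Proof.* (1) The matrix $W$ is block diagonal, and its start block is $1$. Each $F_e$ affinely spans the affine hull of $P_e$, so the step, accept and dump blocks are positive definite. Interpolating $\langle\mathsf{source},p_0\rangle$ on $F$ shows that the source block dominates $2K_0\sum_{q\in F}\langle\mathsf{source},q\rangle$, which is positive definite too.

For the first two terms of (5), take a start item $i$ of weight $1$ and a source item $k$ of weight $-1$, both at $p_0$, with $w_{ii}=1$ and $w_{ki}=-1$. Adding the flows for the remaining terms gives $\mathcal F^\circ$.

(2) Let $j_1,\dots,j_N$ be a solution. Form a chain consisting of:

- a start item of weight $1$;
- for $1\le r\le N$, an item of type $e_r=\mathsf{step}_{j_r}$ at $p_{r-1}$, of weight $2^{-r}$;
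- an accept item at $p_N$, of weight $2^{-N}$.

Let each item send its whole output to the next. By Lemma 4.1 this is a positive flow. Its moment equals
$$\langle\mathsf{start},p_0\rangle-\langle\mathsf{source},p_0\rangle+\sum_{r=1}^N2^{-r}\big(U_{e_r}(p_{r-1})-U_{\mathsf{dump}}(p_r)\big)+2^{-N}U_{\mathsf{accept}}(p_N),$$
because in this expression the dump terms cancel and the source terms telescope.

The coefficients of the terms $U_e(p)$ have absolute values summing to at most $2$. After interpolation, each $U_e(q)$ with $q\in F_e$ therefore has a coefficient of absolute value at most $2K_0$. So $W$ minus the moment of the chain is a positive combination of the $U_e(q)$. Add the corresponding positive flows to the chain.

(3) Use the infinite chain, with no accept item. The same computation applies, with absolutely convergent sums. ∎

## 5. The circuit of a flow

### 5.1 Padding

Let $\mathbf 1$ denote a vector of ones. Let $\omega$ be the largest absolute value of an entry of $W^{-1}$, and put
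$$\sigma=\mathbf 1^\top W\mathbf 1,\qquad\Lambda=\sigma(1+3\omega+\omega^2\sigma).$$

Consider any flow with moment $W$. Let $H$ be the matrix with rows $t_i^\top$, let $d$ be the vector of weights, and let $D=\operatorname{diag}(d)$. Then $W=H^\top DH$, $H\mathbf 1=\mathbf 1$ and $\sum d_i=\sigma$. Define
$$\Pi=HW^{-1}H^\top D,\qquad w'=\frac\Lambda\sigma\,dd^\top-w\Pi-\Pi^\top w+\Pi^\top w\Pi .$$

**Lemma 5.1.** *We have*
$$(w+w')H=(w+w')^\top H=\frac\Lambda\sigma\,dd^\top H.\tag{6}$$
*The $i$th row of $w'$ sums to $(\Lambda-b_{e(i)})d_i$, and its $i$th column sums to $(\Lambda-a_{e(i)})d_i$. If the flow is positive, all entries of $w'$ are positive.*

*Proof.* We have
$$w+w'=\tfrac\Lambda\sigma dd^\top+(1-\Pi)^\top w(1-\Pi)$$
and $(1-\Pi)H=0$. This proves (6). Applying (6) to $\mathbf 1$ gives the row and column sums.

For a positive flow, $|\Pi_{ik}|=|t_i^\top W^{-1}t_k|\,d_k\le\omega d_k$. Since $b_e\le1$ and $a_e\le2$, the $(i,k)$ entries of $w\Pi$, $\Pi^\top w$ and $\Pi^\top w\Pi$ are bounded in absolute value by $\omega d_id_k$, $2\omega d_id_k$ and $\omega^2\sigma d_id_k$ respectively. Hence $w'_{ik}\ge d_id_k$. ∎

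### 5.2 The construction

We attach to the flow an RC circuit with terminal set $T$. Each internal node has a type $e$, a weight and a position in $\Sigma_e$.

- Each item $i$ gives a node of type $e(i)$, weight $d_i$ and position $t_i$.
- Each nonzero entry $c=w_{ik}$ gives two nodes of weight $c$, of types $\mathsf{link}^+$ and $\mathsf{link}^-$. Their positions are the barycentric coordinates of $p(k)$ in their respective blocks. Three capacitors of capacitance $c$ form a path from $i$ through the $+$ node and then the $-$ node to $k$. We call this path a **relay**.
- Each nonzero entry $c=w'_{ik}$ gives a relay in the same way, with nodes of types $\mathsf{pad}^+$ and $\mathsf{pad}^-$ at their only possible positions.
- Every internal node, of type $e$, weight $c$ and position $t$, is joined to each terminal $\alpha\in e$ by a resistor of conductance $ct_\alpha$. It is also joined to $e^*$ by a capacitor of capacitance $c$.

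Components of value zero are omitted. A finite positive flow gives a genuine RC circuit. This circuit is connected: all entries of $w'$ are positive, and every terminal is used because $W$ is positive definite and $\Omega$ lies in the interior of $\Delta$.

A countable positive flow gives a countable circuit of finite total admittance. The flow $\mathcal F^\circ$ gives a finite circuit $\Gamma^\circ$ in which some component values are negative. The power and Kirchhoff's law make sense in all three cases.

**Proposition 5.2.** *There is a symmetric matrix $Y$ over $\mathbb Q(s)$, computable from the instance, with the following property. For every flow with moment $W$, every $s>0$ and every $\psi\in\mathbb R^T$, the circuit of the flow carries a bounded extension of $\psi$ that obeys Kirchhoff's current law off $T$ and has power $\psi^\top Y(s)\psi$. The entries of $Y$ have numerators of degree at most $9$ and denominators of degree at most $8$.*

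*Proof.* For a terminal $\alpha$ in the block of a type $e$, put $f_\alpha=\psi_\alpha+s\psi_{e^*}$ and $g_\alpha=\psi_\alpha^2+s\psi_{e^*}^2$. Consider a node of weight $c$, position $t$ and potential $\phi$. The components joining it to terminals have power
$$c\big((1+s)\phi^2-2\phi\;t\cdot f+t\cdot g\big).$$

Now take a relay of weight $c$ from $i$ to $k$. Let $t_\pm$ be the positions of its two nodes, and put $f_\pm=t_\pm\cdot f$. In the potentials of these two nodes, the quadratic part of the power is $c$ times
$$\begin{pmatrix}1+3s&-s\\-s&1+3s\end{pmatrix}=\begin{pmatrix}\theta_0&\theta_1\\ \theta_1&\theta_0\end{pmatrix}^{-1},\qquad \theta_0=\frac{1+3s}{\Theta},\quad\theta_1=\frac s\Theta,$$
where $\Theta=(1+2s)(1+4s)$. Imposing Kirchhoff's law at the two nodes leaves $c$ times
$$s(\phi_i^2+\phi_k^2)+(t_++t_-)\cdot g-\theta_0(f_++s\phi_i)^2-\theta_0(f_-+s\phi_k)^2-2\theta_1(f_++s\phi_i)(f_-+s\phi_k).$$

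For each of the two kinds of relay, $t_+$ and $t_-$ are fixed linear functions of $t_i$. They are also fixed linear functions of $t_k$. For links this follows from $M_{e(i)}p(i)=p(k)$, and for pads the positions are constant. Here we use that the coordinates of a position sum to $1$, so that affine functions on the separate blocks combine into one linear function.

Thus every term except $-2\theta_1s^2\phi_i\phi_k$ can be written using just one end of the relay. We sum each such term over the other end, using the row and column sums of $w$ and $w'$. As a function of the item potentials $\phi=(\phi_i)$, the total power becomes
$$h_0\,\phi^\top D\phi-2\theta_1s^2\,\phi^\top(w+w')\phi-2\,\phi^\top DH\hat f+\operatorname{tr}(W\hat g),\tag{7}$$
where $h_0=1+s+2\Lambda(s-\theta_0s^2)$. The vector $\hat f$ is linear in $\psi$, and the matrix $\hat g$ is quadratic in $\psi$. Neither depends on the flow. Their coefficients are computable elements of $\mathbb Q(s)$, have denominators dividing $\Theta$, and are $O(s)$ as $s\to\infty$.

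We look for a critical point of the form $\phi=H\xi$. Put $J=\mathbf 1\mathbf 1^\top W/\sigma$, an idempotent matrix. Then $dd^\top H=\sigma DHJ$. By (6), half the gradient of (7) at $H\xi$ is
$$DH\big((h_0-2\Lambda\theta_1s^2J)\,\xi-\hat f\big).$$
Put
$$h_1=h_0-2\Lambda\theta_1s^2=1+s+2\Lambda s\,\frac{1+s}{1+2s}.$$
For $s>0$ we have $h_0\ge h_1>0$, and the gradient vanishes at
$$\xi=\big(h_0^{-1}(1-J)+h_1^{-1}J\big)\hat f .$$
The resulting potential is bounded and obeys Kirchhoff's law at every internal node. Its power is
$$\operatorname{tr}(W\hat g)-\hat f^\top W\big(h_0^{-1}(1-J)+h_1^{-1}J\big)\hat f .$$
This quadratic form in $\psi$ does not depend on the flow. We define $Y$ to be its symmetric matrix.

Both $\Theta h_0$ and $\Theta h_1$ are cubic polynomials. So the entries of $Y$ have the common denominator $\Theta\cdot\Theta h_0\cdot\Theta h_1$, of degree $8$. They are $O(s)$ at infinity, which bounds the degrees of the numerators by $9$. ∎

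From now on $Y$ denotes this matrix, and $\widetilde Y(s)=Y(s^2)/s$.

**Corollary 5.3.** *If the instance has a finite solution, $Y$ is the response of a connected RC circuit. If it has an infinite solution, $Y$ is a pointwise limit on $(0,\infty)$ of responses of RC circuits.*

*Proof.* The first claim follows from Propositions 4.3 and 5.2.

For the second, take the circuit of a countable positive flow with moment $W$. Exhaust it by finite subcircuits containing $T$, with responses $Y^{(N)}$. Fix $s>0$ and $\psi$, and let $\phi$ be the potential from Proposition 5.2. The total admittance is finite, so summation by parts shows that $\phi$ minimizes the power among bounded extensions of $\psi$.

Restricting $\phi$ gives $\psi^\top Y^{(N)}\psi\le\psi^\top Y\psi$, and the left side is nondecreasing in $N$. The minimizers for the finite subcircuits can be taken bounded by $\max|\psi_\alpha|$. A subsequence converges pointwise to a bounded extension of $\psi$. By Fatou's lemma, its power is at most $\lim\psi^\top Y^{(N)}\psi$. Hence this limit equals $\psi^\top Y\psi$. ∎

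### 5.3 Conservation laws

Whether or not the instance has a solution, we can read properties of $Y$ from the signed circuit $\Gamma^\circ$.

Group the types into five **classes**: one containing all instruction types, and one for each relay type. In $\Gamma^\circ$, a node of type $e$ and weight $c$ has total capacitance $r(e,B)\,c$ to the nodes of class $B$. For an instruction type $e$,
$$r(e,\mathsf{link}^+)=b_e,\quad r(e,\mathsf{link}^-)=a_e,\quad r(e,\mathsf{pad}^+)=\Lambda-b_e,\quad r(e,\mathsf{pad}^-)=\Lambda-a_e .$$
For a relay type $e$, we have $r(e,B)=1$ when $B$ is the instruction class or the relay type of the same kind and opposite sign. All other values are $0$.

Give each anchor its unit vector as position. Define a signed measure $c^\circ$ as follows: for each capacitor of $\Gamma^\circ$ between positions $t$ and $t'$, place its capacitance at both $(t,t')$ and $(t',t)$.

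**Lemma 5.4.** *The matrix $Y$ is regular at $0$, $Y_0$ is block diagonal with zero row sums, and*
$$Y_1=\tfrac12\int(t-t')(t-t')^\top dc^\circ.\tag{8}$$
*For a class $B$, let $\psi^B$ be $1$ on the blocks of types in $B$ and $0$ on the blocks of other types. On anchors put*
$$\psi^B_{e^*}=\begin{cases}-r(e,B)&\text{if }e\notin B,\\ 1+\sum_{B'}r(e,B')&\text{if }e\in B.\end{cases}$$
*Then $Y(s)\psi^B=s\eta$ for a constant vector $\eta$ supported on the anchors.*

*Proof.* At $s=0$, the internal block of the Laplacian of $\Gamma^\circ$ is diagonal, and its entries are the nonzero weights. So the Schur complement exists and is regular at $0$. By Proposition 5.2 it equals $Y$.

At $s=0$, a node of position $t$ has potential $t\cdot\psi$ and is joined only to terminals of its own block. This proves the claim about $Y_0$. The power is stationary in the internal potentials, so differentiating it at $s=0$ gives (8).

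The vector $\psi^B$ is well defined, because types sharing an anchor have the same class and the same values of $r$. Give each internal node the value of $\psi^B$ on its block. Then no resistor carries current. The anchor values are chosen so that the capacitor currents balance at each internal node, for every $s$. Since the only terminals meeting capacitors are anchors, the last claim follows. ∎

# Part III. The Image of the Black Box Functor

A circuit realizing $\widetilde Y$ need not resemble those of Part II. We now show that its skeleton nevertheless contains a solution.

## 6. Reading a solution from a skeleton

**Proposition 6.1.** *Let $c$ be a skeleton of $Y$. There are finite positive measures $\mu_e$ on the simplices $P_e$ such that $\mu_{\mathsf{start}}$ has mass $1$ and*
$$\sum_eb_e\,(M_e)_*\mu_e=\sum_ea_e\,\mu_e ,\tag{9}$$
*where the sums run over instruction types. If the marginal of $c$ is supported on at most $\nu$ points, so is the measure (9).*

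*Proof.* For a type $e$ and a set $B$ of blocks, let $c_{e,B}$ be the first marginal of the restriction of $c$ to $\Sigma_e\times\bigcup_{e'\in B}\Sigma_{e'}$. Put $\mu_e=c_{e,\{e^*\}}$. Define $c^\circ_{e,B}$ and $\mu_e^\circ$ from $c^\circ$ in the same way. By construction,
$$c^\circ_{e,B}=r(e,B)\,\mu^\circ_e .$$

Comparing (S1) with (8) gives, for distinct blocks $e$ and $e'$,
$$\int_{\Sigma_e\times\Sigma_{e'}}t\,t'^\top dc=\int_{\Sigma_e\times\Sigma_{e'}}t\,t'^\top dc^\circ.\tag{10}$$
Summing the entries shows that $c$ and $c^\circ$ give $\Sigma_e\times\Sigma_{e'}$ the same mass. So $\mu_{\mathsf{start}}$ has mass $1$. Also, $c$ is positive, so it vanishes on every pair of blocks on which $c^\circ$ vanishes. Thus $c$ pairs a type $e$ only with $e^*$ and with types of other classes.

For a class $B$ not containing $e$, apply (S3) to $\psi^B$. It says that $\int f\,dc_{e,B}=r(e,B)\int f\,d\mu_e$ for all Lipschitz $f$. Hence
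$$c_{e,B}=r(e,B)\,\mu_e.\tag{11}$$

It follows that the marginals of $c$ and $c^\circ$ on $\Sigma_e$ are $\rho_e\mu_e$ and $\rho_e\mu^\circ_e$. Here $\rho_e=1+\sum_Br(e,B)$ is $1+2\Lambda$ or $3$, and so is positive. No capacitor of $\Gamma^\circ$ joins two nodes of the same type. So for $\psi$ supported in $e$, (S2) and (8) give
$$\int(\psi\cdot t)^2\,d\mu_e\le\int(\psi\cdot t)^2\,d\mu_e^\circ.\tag{12}$$

With $e$ running over instruction types, consider
$$S(c)=\sum_e\int_{\Sigma_e\times\Sigma_{\mathsf{link}^+}}|M_e\pi t-\pi t'|^2dc+\int_{\Sigma_{\mathsf{link}^+}\times\Sigma_{\mathsf{link}^-}}|\pi t-\pi t'|^2dc+\sum_e\int_{\Sigma_{\mathsf{link}^-}\times\Sigma_e}|\pi t-\pi t'|^2dc .$$
Expand the squares. By (10), the cross terms are the same for $c$ and $c^\circ$. By (11), the remaining terms add up to
$$\sum_e\int\big(b_e|M_e\pi t|^2+a_e|\pi t|^2\big)\,d\mu_e+2\int|\pi t|^2d\mu_{\mathsf{link}^+}+2\int|\pi t|^2d\mu_{\mathsf{link}^-},$$
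and the same formula holds for $c^\circ$ with the measures $\mu^\circ_e$. So (12) gives $S(c)\le S(c^\circ)$.

But $S(c^\circ)=0$, because the integrands vanish on the corresponding capacitors of $\Gamma^\circ$. Since $c$ is positive, each integrand vanishes $c$-almost everywhere on its domain. Identify $\Sigma_e$ with $P_e$ using $\pi$. Taking marginals and using (11) once more gives
$$\sum_eb_e(M_e)_*\mu_e=\mu_{\mathsf{link}^+}=\mu_{\mathsf{link}^-}=\sum_ea_e\mu_e .$$
Finally, $\mu_{\mathsf{link}^+}$ is dominated by the marginal of $c$, which proves the last claim. ∎

**Corollary 6.2.** *If $\widetilde Y$ is approximable, the instance has an infinite solution. If $\widetilde Y$ is realized by an RLC circuit with $\nu$ nodes, the instance has a finite solution of length at most $\nu$.*

*Proof.* By Lemma 5.4 and Theorem 3.2, $Y$ has a skeleton. Let $\mu$ be the resulting measure (9). The left side of (9) shows that $p_0$ is an atom of $\mu$.

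Suppose we have chosen $j_1,\dots,j_r$ so that $p_r$ is an atom of $\mu$. By the right side of (9), $p_r$ is an atom of some $\mu_e$ with $a_e>0$. This type is not $\mathsf{dump}$, because $p_r$ has $z>0$. If it is $\mathsf{accept}$, then $p_r\in A$, and we have a finite solution by Lemma 4.1. If it is $\mathsf{step}_j$, then $p_r\in P$, and the left side of (9) shows that $M_jp_r$ is an atom of $\mu$. In that case we put $j_{r+1}=j$ and continue.

If the process never stops, Lemma 4.1 shows that it produces an infinite solution. If it stops, repeating the finite solution gives an infinite one. This proves the first claim.

For the second, we may assume that $\mu$ has at most $\nu$ atoms. The points $p_r$ are distinct, so the process stops within $\nu$ steps. ∎

## 7. The main theorem

*Proof of Theorem 1.2.* The matrix $\widetilde Y$ has size $4m+29$. By Proposition 5.2 it is computable and its entries have degree at most $18$. The "if" directions, with LC circuits, follow from Corollary 5.3 and the change of variable in Section 2. The "only if" directions and the bound on the length are Corollary 6.2. ∎

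*Proof of Theorem 1.1.* Neary [Ne] proved that the existence of a finite solution is undecidable for instances with five pairs. Dong and Liu [DL], improving on Halava and Harju [HH], proved that the existence of an infinite solution is undecidable for eight pairs. Larger alphabets reduce to binary ones by a code of fixed length. A pair of two empty words makes either problem trivial, so excluding such pairs is harmless. Theorem 1.2 now gives the result for $n=49$ and $n=61$ respectively.

For larger $n$, add zero rows and columns. This preserves realizability and approximability, since we may add isolated terminals. Conversely, merging the extra terminals with an old one turns a realization or approximation of the larger matrix into one of the smaller.

The same matrices settle the LC case. The matrices $Y(s)$ and $Y(1/s)$ settle the RC and RL cases. ∎

A recent preprint [P4] proves undecidability of Post's problem for four pairs. With that result, $49$ becomes $45$.

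We finish with three consequences.

**Corollary 7.1.** *No computable function of a realizable $49\times49$ matrix over $\mathbb Q(s)$ bounds the number of nodes in its smallest realization, even when the entries have degree at most $18$. There is a $33\times33$ matrix that is approximable but not realizable.*

*Proof.* By Theorem 1.2, such a bound would give a computable bound on the length of a shortest solution, and so would decide Post's problem for five pairs. For the second claim, the single pair $(1,11)$ has an infinite solution but no finite one. ∎

**Corollary 7.2.** *Let $n\ge41$. Among $n\times n$ matrices over $\mathbb R(s)$ with entries of degree at most $18$, neither realizability nor approximability is a semialgebraic condition on the coefficients.*

*Proof.* For $a\ge1$, let $v_a$ be the word $41^a4$. It is a concatenation of the words $4$ and $11$ exactly when $a$ is even. Hence the instance with pairs
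$$(4,v_a),\quad(11,\text{empty}),\quad(4,\text{empty})$$
has a finite solution exactly when $a$ is even.

The instance with pairs $(4,v_a)$ and $(11,4)$ has an infinite solution exactly when $a$ is even. Indeed, a solution must begin with the first pair, so $a$ must be even. If $a$ is even, then after $r\ge1$ moves the second word is a concatenation of more than $r$ pieces $4$ or $11$, and the first word can go on copying it piece by piece.

In both families, the matrices $M_j$ are affine functions of $\lambda=10^{-a}$. The formulas for $W$, $\Lambda$ and $Y$ make sense for all $\lambda\in(0,1)$, since $W$ remains positive definite, and they are semialgebraic in $\lambda$. If either condition were semialgebraic, then after adding zero rows and columns we would obtain a semialgebraic subset of $\mathbb R$ containing $10^{-a}$ exactly for even $a$. No finite union of points and intervals has this property. ∎

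The synthesis problem is often posed for ports. A **port** is an ordered pair of distinct nodes in the same connected component. The **impedance matrix** sends the currents driven through the ports to the voltages across them. In this formulation the designer may choose which ports share nodes.

**Corollary 7.3.** *It is undecidable whether a $1176\times1176$ matrix over $\mathbb Q(s)$ is the impedance matrix of an RLC circuit with ports.*

*Proof.* Take $m=5$ and number the terminals $0,\dots,48$. The matrix $\widetilde Y$ has zero row sums. If it is realizable, it has a connected realization by Corollaries 6.2 and 5.3, and hence has rank $48$. So we may assume its rank is $48$. Put a port on each of the $\binom{49}2=1176$ pairs $i<j$, and let $Z$ be the impedance matrix computed from $\widetilde Y$. A realization of $\widetilde Y$ realizes $Z$.

Conversely, suppose a circuit realizes $Z$. Let $\beta_{ij}$ be the difference of the unit vectors at the two nodes of port $ij$. Then $Z(1)$ is the Gram matrix of these vectors for a positive definite form on their span. Its kernel therefore forces
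$$\beta_{0j}-\beta_{0i}=\beta_{ij}\qquad(0<i<j).$$
So any two of the ports $0i$ share either their first node or their second node, but not both.

If any two elements of a set are related by one of two equivalence relations, then one of these relations is total. Hence the $48$ ports $0i$ all share their first node or all share their second, and their other nodes are distinct. With these $49$ nodes as terminals, the circuit has response $\widetilde Y$. ∎
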